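# Compactness with less paring: gasket deformation spaces and Sierpiński carpet hyperbolic components

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lodge, Luo and Mukherjee proved that the pared deformation space of a critically fixed anti-rational map with polyhedral graph is bounded. We show that it suffices to pare the Fatou components in a vertex cover of the Tischler graph. The remaining components may degenerate arbitrarily. This follows from a compactness criterion for hyperbolic maps with connected Julia set. The same criterion shows that every Sierpiński carpet hyperbolic component is bounded, as conjectured by McMullen.

## 1. Introduction

A *map* is a rational or anti-rational map of degree $d\ge2$. A set of maps is *bounded* if it is relatively compact modulo Möbius conjugacy. We write $P_f$ for the closure of the forward orbit of the critical values of $f$.

Let $\Gamma$ be a simple 2-connected plane graph with $d+1$ vertices. Let $\mathcal R_\Gamma$ be the critically fixed anti-rational map whose Tischler graph $\mathscr T$ is dual to $\Gamma$ [LLM1]. The vertices $v$ of $\mathscr T$ correspond to the fixed Fatou components $U_v$, of degrees $d_v$. The edges correspond to the repelling fixed points.

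The hyperbolic component $\mathcal H_\Gamma$ of $\mathcal R_\Gamma$ is parametrized by the product $\prod_v\mathcal B^-_{d_v}$ of spaces of normalized anti-Blaschke products [LLM2, §4.1]. Let $\mathcal B_q^-(\kappa)$ consist of those $B\in\mathcal B^-_q$ with $\log|B'|\le\kappa$ at every fixed point on the circle. For a set $S$ of vertices, let $\mathcal H_\Gamma(S,\kappa)\subset\mathcal H_\Gamma$ be the image of
$$\prod_{v\in S}\mathcal B^-_{d_v}(\kappa)\times\prod_{v\notin S}\mathcal B^-_{d_v}.$$
This set always contains the pared deformation space $\mathcal H_\Gamma(\kappa)$ of [LLM2], in which every vertex is constrained.

### Previous results

- Lodge, Luo and Mukherjee [LLM2, Theorem 1.1] proved that $\mathcal H_\Gamma(\kappa)$ is bounded for all $\kappa$ if and only if $\Gamma$ is polyhedral. The full component $\mathcal H_\Gamma$ is never bounded [LLM2, Proposition 4.16].
- Their theorem is an analogue of McMullen's conjecture [M2, Question 5.3] that hyperbolic components with Sierpiński carpet Julia set are bounded.
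- Luo [L] proved that quasi post-critically finite sequences in carpet components are bounded.
- Dudko and Luo [DL] proved the conjecture for components of *disjoint type*, that is, with $2d-2$ attracting cycles. Earlier boundedness theorems for quadratic and bicritical maps are due to Epstein [E] and Nie–Pilgrim [NP].
- According to [DL, Remark 1.2], Kahn presented an approach to carpet components of all types in lectures in 2022. It estimates degeneration around disjoint small Julia sets. I know of no written proof. In the carpet case the argument below is of the same general kind and may overlap with his.

### New results

**Theorem A.** Suppose $S$ contains at least one endpoint of each edge of $\mathscr T$. Then $\mathcal H_\Gamma(S,\kappa)$ is bounded for all $\kappa$ if and only if $\Gamma$ is polyhedral.

So each repelling fixed point needs to be pared from one side only. If $\mathscr T$ is the cube, for example, four of the eight Fatou components can be left unconstrained.

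When $S$ omits a vertex and $\kappa$ is large, $\mathcal H_\Gamma(S,\kappa)$ lies in no $\mathcal H_\Gamma(\kappa')$. Indeed, the multiplier of $\bar z^{q-1}(\bar z-a)/(1-a\bar z)$ at $1$ tends to infinity as $a\uparrow1$. I do not claim that the condition on $S$ is optimal.

**Theorem B.** Fix $d\ge2$, $m\ge3$ and $M\ge0$. Consider the hyperbolic maps $f$ of degree $d$ with connected Julia set such that exactly $m$ Fatou components meet $P_f$, and some completely invariant union $\Omega$ of Fatou components satisfies:

1. the components of $\Omega$ are Jordan domains with pairwise disjoint closures;
2. in every other Fatou component, $P_f$ has hyperbolic diameter at most $M$.

These maps form a bounded set.

**Corollary C (McMullen's conjecture).** Every hyperbolic component of rational or anti-rational maps with Sierpiński carpet Julia set is bounded.

Theorems A and B allow touching Fatou components together with unrestricted degeneration. They therefore go beyond both the carpet setting and the quasi post-critically finite setting.

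### Method

Annular covers and wide rectangles come from Kahn [K]. The separation into arc and loop degeneration, and the idea of Lemma 4.1, follow [DL]. The loop estimate is Thurston's argument [DH].

The key step is Proposition 4.4. A wide family of arcs makes some periodic Fatou component very long in an ambient hyperbolic metric. At that scale the return map expands distances from the attracting point. This contradicts the forward invariance of the component's own hyperbolic balls.

## 2. Conformal preliminaries

Hyperbolic metrics have curvature $-1$. The strip $\mathbb S=\{0<\operatorname{Im}z<\pi\}$ has metric $|dz|/\sin(\operatorname{Im}z)$.

We write $\operatorname{mod}$ for the modulus (extremal width) of a path family. It is monotone and subadditive, and it does not decrease when paths are replaced by subpaths. We also use two standard facts.

- If $\phi$ is locally conformal or anticonformal, then $\operatorname{mod}\phi(\mathcal F)\le\operatorname{mod}\mathcal F$. If $\phi$ is also at most $q$-to-one, then $\operatorname{mod}\mathcal F\le q\operatorname{mod}\phi(\mathcal F)$.
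- If for each $t$ in a measurable set $E$ the family $\mathcal F$ contains a segment of $\{\operatorname{Re}z=t\}$ of length at most $h(t)$, then $\operatorname{mod}\mathcal F\ge\int_E dt/h(t)$. For constant $h$ this holds for every $E$, using outer measure.

A *crosscut* of a conformal disk is a properly embedded line.

**Lemma 2.1.** Let $\Delta$ be a conformal disk with its hyperbolic metric.

(a) The crosscuts separating two points at distance $L$ have modulus at most $L/\pi+1$.

(b) Let $J,J'$ be disjoint open ideal boundary intervals. The paths from $J$ to $J'$ that meet a given set of diameter $L$ have modulus at most $L/\pi+2$.

(c) If $F:\Delta\to\Delta'$ is a proper holomorphic or antiholomorphic map of disks of degree at most $q$, then
$$\operatorname{dist}(z,F^{-1}(w))\le \operatorname{dist}(F(z),w)+\log 2q .$$
Consequently $\operatorname{diam}E\le2q(\operatorname{diam}F(E)+\log2q)$ for every connected set $E$.

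*Proof.* (a) Take $\Delta=\mathbb S$, with the two points at $i\pi/2$ and $L+i\pi/2$. Each crosscut meets the segment between them. It therefore has Euclidean length at least $\pi$ in $[-\pi/2,L+\pi/2]\times(0,\pi)$. Use the density $1/\pi$ on this box.

(b) Put $J$ and $J'$ on opposite sides of $\mathbb S$, with the given set in $\{0\le\operatorname{Re}z\le L\}$. Use the density $1/\pi$ on $[-\pi,L+\pi]\times(0,\pi)$.

(c) Use unit disk coordinates with $w=0$, and let $s=\operatorname{dist}(z,F^{-1}(0))$. The Blaschke factorization gives
$$|F(z)|\ge\tanh^q(s/2)\ge1-\frac{2q}{e^s+1}.$$
Hence $\operatorname{dist}(0,F(z))\ge s-\log2q$. Taking $w\in F(E)$, we see that $E$ is covered by at most $q$ balls of radius $\operatorname{diam}F(E)+\log2q$. ∎

### Arcs and annular covers

Let $X$ be the complement in $\widehat{\mathbb C}$ of $m\ge3$ disjoint closed Jordan disks, called the *disks of $X$*. An *arc* of $X$ is a path, not necessarily simple, with interior in $X$ and endpoints on $\partial X$. Homotopies of arcs take place in $\overline X$ and keep the endpoints on $\partial X$. An arc is *essential* if it is not homotopic into $\partial X$.

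The diameters of essential arcs are bounded below. So their modulus $W(X)$ is finite, and any path contains only finitely many of them.

For a disk $D$ of $X$, let $A_D=\mathbb S/\ell\mathbb Z$ be the annular cover of $X$ associated with $\partial D$. Its bottom circle projects homeomorphically to $\partial D$. Its top circle contains countably many disjoint open *top intervals* that cover components of $\partial X$. These correspond bijectively to the homotopy classes of oriented essential arcs starting on $\partial D$.

Gluing $D$ to the bottom of $A_D$ gives a conformal disk $\widehat D(X)\supset D$, with a locally conformal projection onto $X\cup D$. Inessential arcs based on $\partial D$ lift with both ends on the bottom. This gives the following fact.

> (†) A closed curve that meets $D$ and contains no essential arc lifts to a closed curve in $\widehat D(X)$. It is therefore null-homotopic in $X\cup D$.

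Call a top interval $J=(a,b)+i\pi$, and its homotopy class, *wide* if $b-a>4$. Its *rectangle* is $R_J=(a+2,b-2)\times(0,\pi)$.

**Lemma 2.2** (compare [K]). There are at most $6m$ wide oriented classes, and each rectangle projects injectively to $X$. The paths crossing $A_D$ that are not contained in a rectangle have modulus at most $C(m)$. In particular, the essential arcs in non-wide classes have modulus at most $mC(m)$.

*Proof.* Work in the universal cover $\mathbb S$, and let $I$ be its bottom line. Seen from $x+iy\in R_J$, the part of the top line outside $J$ has harmonic measure at most
$$\frac{\sin y}{\pi}\int_2^\infty\frac{du}{\cosh u-1}<\frac{\sin y}{3\pi}.$$
The bottom and top lines have harmonic measures $1-y/\pi$ and $y/\pi$, and both are at least $(\sin y)/\pi$. Hence $I$ and $J$ are the two lifts of boundary curves with largest harmonic measure. So each point of $R_J$ determines the unordered pair $\{I,J\}$.

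No nontrivial deck transformation preserves this pair, since its square would fix at least three boundary points. Thus rectangles project injectively, and rectangles of different unoriented classes have disjoint projections. There are at most $3(m-2)$ disjoint, pairwise non-homotopic essential simple arcs. This proves the first assertion.

Let $E\subset\mathbb R/\ell\mathbb Z$ be the complement of the bases of the rectangles. If $x\in E$, each top interval misses $(-\infty,x-2]+i\pi$ or $[x+2,\infty)+i\pi$. Its harmonic measure from $x+i\pi/2$ is therefore at most $1/2-\eta$, for an absolute constant $\eta>0$. By Harnack's inequality, $x+i\pi/2$ is at distance more than $2\epsilon$ from every geodesic spanning a top interval, for an absolute $\epsilon>0$.

These geodesics and the midline of $\mathbb S$ bound the lifted convex core. So the inward normal segments of length $\epsilon$ from $E+i\pi/2$ project disjointly into the convex core. The core has area $2\pi(m-2)$, so $|E|\le2\pi(m-2)/\epsilon$.

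The set $E$ has at most $6m$ components, so its 1-neighborhood $E_1$ also has bounded length. A crossing path contained in no rectangle has Euclidean length at least 1 in $E_1\times(0,\pi)$. This bounds the modulus. ∎

## 3. A compactness criterion

Let $f$ be hyperbolic with connected Julia set. Fix $m\ge3$ and $r>0$, and put $N=(6m)!$.

An *$(m,r)$-frame* consists of $m$ objects. Each is either a *free* Fatou component $U$, which must be a Jordan domain, or a *tame* point $p$ of the Fatou set. Let $K_n$ be the union of the free disks $\overline U$ and the tame disks $\overline B(p,(n+1)r)$. Balls are taken in the hyperbolic metric of the Fatou set. We require:

- **(F1)** The $m$ disks of $K_{N+1}$ are disjoint, and the critical values lie in $\operatorname{int}K_0$.
- **(F2)** Free components map to free components. Each tame point maps within distance $r$ of a tame point.
- **(F3)** Each component of $f^{-N}(K_N)$ contains at most one disk of $K_0$.

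The Schwarz lemma gives $f(K_n)\subset K_{n+1}$. For $n\le N$ put
$$Y_n=\widehat{\mathbb C}\setminus K_n,\qquad X_n=f^{-n}(Y_n).$$
Then $X_N\subset\dots\subset X_0=Y_0$. The inclusion $Y_n\subset X_0$ is a homotopy equivalence, and $f^n:\overline{X_n}\to\overline{Y_n}$ is a covering.

Since Fatou components are simply connected, $X_n$ is the complement of finitely many disjoint closed Jordan disks. By Euler characteristic there are $d^n(m-2)+2$ of them. Call such a disk free or tame according to its image under $f^n$. A free disk of $X_n$ is the closure of a Fatou component. It is either a disk of $X_0$ or a subset of $X_0$.

We impose two topological conditions.

- **(L)** There is no finite cyclic sequence $(\beta_i)$ of essential arcs of $X_0$, with interiors in $X_1$ and endpoints on free disks, such that $f\circ\beta_i$ is homotopic to $\beta_{i+1}$ in $X_0$.
- **(O)** Let $\Sigma$ be any system of disjoint, homotopically nontrivial, pairwise non-homotopic simple closed curves in $Y_1$. Peripheral curves are allowed. Then the matrix
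$$T_{\gamma\sigma}=\sum_\eta\frac1{\deg(f:\eta\to\sigma)}\qquad(\gamma,\sigma\in\Sigma)$$
has spectral radius less than 1. Here $\eta$ runs over the components of $f^{-1}(\sigma)$ homotopic to $\gamma$ in $X_0$.

**Theorem D.** For fixed $d,m,r$, the maps that have an $(m,r)$-frame satisfying (L) and (O) form a bounded set.

The proof occupies Sections 4 and 5. There, $C$ and $c$ denote positive constants depending only on $d,m,r$. A path family is *negligible* if its modulus is at most such a constant. Put $W=W(X_0)$.

Each tame disk of $Y_n$ has a collar in $\operatorname{int}K_{n+1}\setminus K_n$ of modulus at least $c$. Its preimages give collars, again of definite modulus, around the tame disks of $X_n$. An essential arc ending on a tame disk must cross the collar. So such arcs are negligible, in both $X_n$ and $Y_n$.

The other essential arcs of $Y_n$ are essential arcs of $X_0$. Therefore
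$$W(X_n)\le d^nW(Y_n)\le C(W+1).\tag{3.1}$$

## 4. Bounding arcs

We may assume $W\ge1$. Call an essential arc of $X_0$ *good* if both its endpoints lie on free disks and its interior is not contained in $X_N$.

**Lemma 4.1.** The essential arcs of $X_0$ that are not good are negligible.

*Proof.* It remains to consider arcs $\gamma$ with free endpoints and interior in $X_N$. For $0\le j\le N$, such an arc is essential in $X_j$. So $f^j\gamma$ is essential in $Y_j$, and hence in $X_0$.

By Lemma 2.2, outside a negligible family all the arcs $f^j\gamma$ lie in wide classes of $X_0$. Since $N+1>6m$, two of them are then homotopic as oriented arcs. The arcs $f^j\gamma$ with $j<N$ have interior in $X_1$, so this contradicts (L). ∎

Let $D=\overline U$ be a free disk of $X_0$. Denote by $\rho,\rho',\rho''$ the hyperbolic distances of
$$\widehat D(X_0),\qquad\widehat D(X_N),\qquad\widehat D(Y_N),$$
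respectively. Three natural maps relate these surfaces.

- The inclusion $X_N\subset X_0$ lifts to a locally conformal map $\iota:\widehat D(X_N)\to\widehat D(X_0)$. It is the identity on $D$ and commutes with the projections. In particular $\rho\le\rho'$ on $D$.
- The homotopy equivalence $Y_N\subset X_0$ lifts to an embedding $\widehat D(Y_N)\subset\widehat D(X_0)$.
- If $V$ is a disk of $X_N$ with $f^N(V)=D$, then $f^N|V$ extends to a proper holomorphic map $\widehat V(X_N)\to\widehat D(Y_N)$ of degree at most $d^N$.

**Lemma 4.2.** Let $x,y\in U$ and $L=\rho(x,y)$. Then:

(a) $\rho''(x,y)\le L+C$.

(b) If $L\le W$, then $\rho'(x,y)\ge L+cL^2/W-C$.

*Proof.* (a) Put $L''=\rho''(x,y)$. Identify $\widehat D(Y_N)$ with $\mathbb S$ so that $x=i\pi/2$ and $y=L''+i\pi/2$. Each vertical crosscut over $t\in(0,L'')$ meets $D$, and its two end segments cross the annular cover.

Apply Lemma 2.2 and the collar bound. Outside a set of $t$ of measure at most $C$, both end segments lie in rectangles and end over free disks. Such a vertical is also a crosscut of $\widehat D(X_0)$. It separates $x$ from $y$ there, because it crosses the segment $[x,y]$ exactly once. Lemma 2.1(a) now gives $(L''-C)/\pi\le L/\pi+1$.

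(b) Identify $\widehat D(X_0)$ with $\mathbb S$ so that $x=i\pi/2$ and $y=L+i\pi/2$. Let $\gamma_t$ be the vertical crosscut over $t\in(0,L)$. We construct two disjoint subsegments $a_t$ and $b_t$ of $\gamma_t$.

The level set $\{\operatorname{Re}\iota=t\}$ is a locally finite union of crosscuts of $\widehat D(X_N)$, and $\operatorname{Im}\iota$ is strictly monotone on each. A generic path from $x$ to $y$ crosses this level set an odd number of times. So one of these crosscuts separates $x$ from $y$, and hence meets $D$. Let $a_t\subset\gamma_t$ be its image. By Lemma 2.1(a),
$$\operatorname{mod}\{a_t\}\le\rho'(x,y)/\pi+1.\tag{4.1}$$

Next, follow $\gamma_t$ from the top until it first meets $D$. By Lemmas 2.2 and 4.1, outside a set of $t$ of measure at most $C$, this segment lies in a rectangle and projects to a good arc. For such $t$, let $b_t$ be its initial part, ending at the first point $q_t$ that projects into $X_0\setminus X_N$.

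The projection of $b_t$ is an arc of $X_N$ joining two different disks, so it is essential. Rectangles project injectively, so (3.1) gives
$$\operatorname{mod}\{b_t\}\le C_1W$$
for some constant $C_1\ge1$.

The image of $\iota$ projects into $D\cup X_N$, so $q_t\notin a_t$. The segment $a_t$ meets $D$, while $b_t$ does not. Hence $a_t$ and $b_t$ are disjoint.

Put $h=L/(2C_1W)\le1/2$. The set of $t$ for which $b_t$ has Euclidean length at most $h$ has outer measure at most $hC_1W=L/2$. So $a_t$ has length at most $\pi-h$ on a set of measure at least $L/2-C$. It has length at most $\pi$ for every $t$. Therefore
$$\operatorname{mod}\{a_t\}\ge\frac L\pi+\Big(\frac L2-C\Big)\frac h{\pi^2}.$$
Together with (4.1), this proves (b). ∎

**Lemma 4.3.** We have $W\le C(1+\max_U\operatorname{diam}_\rho U)$, where $U$ runs over the periodic free components. An empty maximum is zero.

*Proof.* Consider the good arcs whose essential $X_N$-subarcs all have free endpoints and lie in wide classes of $X_N$. By Lemmas 2.2 and 4.1, they have modulus at least $W-C$. Let $\gamma$ be one of them.

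The initial $X_N$-subarc $e_1$ of $\gamma$ ends on a free disk $V\subset X_0$. Since $\gamma$ ends on a different disk, there is a next essential subarc $e_2$, and it starts on $V$. The part of $\gamma$ up to the end of $e_2$ lifts to a path in $\widehat V(X_N)$. This path meets $V$ and joins two wide top intervals $J,J'$.

We claim that $J\ne J'$. Otherwise $e_2$ ends on the starting disk of $\gamma$, so all of $\gamma$ has been lifted. The lift is homotopic into $J$, and $\widehat V(X_N)$ projects into $X_0$. Then $\gamma$ would be inessential.

There are boundedly many triples $(V,J,J')$. So Lemma 2.1(b) gives
$$W\le C\big(1+\max_V\operatorname{diam}_{\widehat V(X_N)}V\big).$$
For every free disk $V$ of $X_N$, Lemmas 2.1(c) and 4.2(a) give
$$\operatorname{diam}_{\widehat V(X_N)}V\le C\big(1+\operatorname{diam}_\rho f^N(V)\big).$$
Apply this inequality to $V$, and then to $f^N(V)$, using $\rho\le\rho'$. The disk $f^{2N}(V)$ is periodic, which proves the lemma. ∎

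**Proposition 4.4.** $W\le C$.

*Proof.* Suppose that $W\to\infty$ along a sequence of framed maps with the same $d,m,r$. By Lemma 4.3, there are a constant $c_0>0$ and periodic free components $U$ with $\operatorname{diam}_\rho U\ge c_0W$.

The period of $U$ divides $N$. So $f^N$ fixes $U$ and its attracting periodic point $\alpha$. Put $D=\overline U$, and let
$$F:\widehat D(X_N)\to\widehat D(Y_N)$$
be the proper extension of $f^N|D$.

The set $F^{-1}(\alpha)$ has at most $d^N$ points. Pass to a subsequence along which each ratio $\rho'(\alpha,a)/W$, for $a\in F^{-1}(\alpha)$, converges in $[0,\infty]$. Fix $0<\delta<\min(1,c_0/2)$ so small that none of these limits lies in $(0,4\delta]$.

Consider the closed balls centered at $\alpha$ in the hyperbolic metric *of $U$ itself*. They grow continuously and exhaust $U$. So one of them, $B$, satisfies
$$\max_{z\in B}\rho(\alpha,z)=\delta W.$$
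By the Schwarz lemma, $F(B)\subset B$.

By Lemma 4.2(b) and the connectedness of $B$, there is a fixed $\delta'\in(\delta,2\delta)$ such that, for large $W$, some $z\in B$ has $\rho'(\alpha,z)=\delta'W$.

Each $a\in F^{-1}(\alpha)$ satisfies either $\rho'(\alpha,a)=o(W)$ or $\rho'(\alpha,a)\ge4\delta W$. In both cases $\rho'(z,a)\ge\delta'W-o(W)$. Lemmas 4.2(a) and 2.1(c) give
$$\rho(\alpha,F(z))\ge\rho''(\alpha,F(z))-C\ge\delta'W-o(W)>\delta W.$$
This contradicts $F(z)\in B$. ∎

By (3.1), the essential arcs of every $X_n$ with $n\le N$ are now negligible.

## 5. Bounding loops, and the proof of Theorem D

**Lemma 5.1.** Every closed geodesic of $X_n$, for $n\le N$, has length at least $c$.

*Proof.* Since $X_n$ covers $Y_n\subset X_0$, it suffices to treat $X_0$. Let $\Sigma$ be the set of its primitive closed geodesics of length less than 1, including peripheral ones. Put $v_\gamma=\pi/\ell_{X_0}(\gamma)$.

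By the collar lemma these geodesics are simple and disjoint. Each $\gamma\in\Sigma$ has an embedded collar whose core circles have modulus at least $v_\gamma-1$.

We first show that the circles not contained in $X_1$ are negligible. Discard those containing an essential arc of $X_1$. By (†), any other such circle meets a disk $V$ of $X_1$ and is null-homotopic in $X_1\cup V$. The circle lies in $X_0$ and is nontrivial there, so $V$ is tame.

Let $V^+$ be the component of $f^{-1}(K_2)$ containing $V$. The circles that leave $\operatorname{int}V^+$ cross the collar of $V$, so they are negligible. Those inside $V^+$ surround a tame ball of radius $r$. By Lemma 2.1(c), $V^+$ has bounded diameter in its Fatou component. The hyperbolic metric of that component then shows that these circles are negligible too.

The circles contained in $X_1$ are disjoint, so they lie in boundedly many homotopy classes $\eta$ of $X_1$. Each class has modulus at most $\pi/\ell_{X_1}(\eta)$.

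Suppose $\ell_{X_1}(\eta)<1$, and write $f\circ\eta\simeq\sigma^q$ with $\sigma$ primitive in $Y_1$. Then
$$q\,\ell_{X_0}(\sigma)\le q\,\ell_{Y_1}(\sigma)=\ell_{X_1}(\eta).$$
So $\sigma$ represents an element of $\Sigma$, the class $\eta$ is a degree $q$ lift of $\sigma$, and its modulus is at most $v_\sigma/q$.

Summing over classes gives $v\le Tv+C\mathbf 1$, where $T$ is the matrix in (O). Hence
$$v\le C\sum_{j\ge0}T^j\mathbf 1.$$
Only finitely many matrices $T$ can occur for given $d$ and $m$, so $v$ is bounded. ∎

*Proof of Theorem D.* Normalize so that $0,1,\infty$ lie in three different disks of $K_0$. By (F3), they lie in different disks of each $X_n$.

We claim that points $p,p'$ in different disks of $X_n$ are at spherical distance at least $c$. Otherwise, a round annulus of very large modulus separates $p,p'$ from two of $0,1,\infty$. Each side of the annulus meets at least two disks. So no core circle is null-homotopic in $X_n\cup V$ for a single disk $V$.

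By (†), every core circle either contains an essential arc or is a nontrivial loop in $X_n$. Circles of the first kind are negligible. Those of the second kind lie in boundedly many classes, each negligible by Lemma 5.1. This bounds the modulus of the annulus and proves the claim.

At least $(d^3-1)(m-2)\ge d+2$ disks of $X_3$ are disjoint from $K_0$. Choose points $y_1,\dots,y_{d+2}$ in distinct such disks. The components of $f^{-3}(K_4)$ containing them are these disks together with their collars. They are distinct and contain no critical value. So the $d(d+2)$ preimages of the points $y_j$ lie in distinct disks of $X_4$.

Now take a sequence of normalized maps. After passing to a subsequence, the points $y_j$ have distinct limits, and so do their preimages. We may also assume that the maps converge, locally uniformly off at most $d$ points, to a rational or anti-rational function $\varphi$ of degree at most $d$. The convergence is uniform if $\deg\varphi=d$ [DeM, §4].

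For at least two indices $j$, no limiting preimage of $y_j$ is an exceptional point. So $\varphi$ takes two different values, each at $d$ distinct points. Hence $\deg\varphi=d$. ∎

## 6. Proofs of Theorem B and Corollary C

We use McMullen's theorem [M1, Theorem B.4]. For a rational map, the Thurston matrix of a multicurve in $\widehat{\mathbb C}\setminus P_f$ has spectral radius at most 1. Equality requires a Lattès map or a rotation domain. In particular, the inequality is strict for hyperbolic maps.

The strict inequality also holds for hyperbolic anti-rational maps. Indeed $P_{f^2}=P_f$, and the matrix for $f^2$ dominates the square of the matrix for $f$.

**Lemma 6.1.** Suppose a frame has exactly one object for each Fatou component meeting $P_f$, and no other objects. Suppose also that $P_f\subset\operatorname{int}K_0$ and $f(K_0)\subset K_0$. Then (L) and (O) hold.

*Proof.* Suppose $(\beta_i)$ is a cycle violating (L). We have $f^{-1}(X_0)\subset X_0$, and each free boundary curve is a component of $f^{-1}(\partial X_0)$. So we can lift homotopies repeatedly. For every $n$, this gives an $f^n$-lift of $\beta_0$ homotopic in $X_0$ to $\beta_{-n}$.

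The compact path $\beta_0$ avoids $P_f$, so by hyperbolicity the diameters of these lifts tend to zero. This is impossible for essential arcs of the fixed surface $X_0$. Thus (L) holds.

By (F3), lifts of peripheral curves are trivial or peripheral. So the matrix in (O) is block triangular. The peripheral block is a submatrix of the matrix of the map $U\mapsto f(U)$, with weights $1/\deg(f|U)$. Every cycle of Fatou components contains a critical point, so this block has spectral radius less than 1.

Every disk of $K_0$ meets $P_f$. Hence the non-peripheral curves form a multicurve in $\widehat{\mathbb C}\setminus P_f$. Its Thurston matrix dominates the remaining block, and McMullen's theorem gives (O). ∎

*Proof of Theorem B.* Declare the components of $\Omega$ that meet $P_f$ to be free. In every other component $U$ meeting $P_f$, choose a tame point $p_U$ as follows.

If $U$ is periodic, take its attracting periodic point, which lies in $P_f$. Otherwise proceed by induction on the preperiod. By Lemma 2.1(c), the point $p_{f(U)}$ has a preimage $p_U\in U$ at bounded distance from $P_f\cap U$.

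For some $r=r(d,m,M)$, every set $P_f\cap U$ then lies in the open ball $B(p_U,r)$. Conditions (F1) and (F2) hold, and $f(K_0)\subset K_0$. Condition (F3) holds because the interior of each disk of $X_N$ lies in a single Fatou component. Now apply Lemma 6.1 and Theorem D. ∎

*Proof of Corollary C.* The complementary components of a Sierpiński carpet are Jordan domains with disjoint closures. So we may take $\Omega$ to be the entire Fatou set.

By stability, the number $m$ of Fatou components meeting $P_f$ is constant on the hyperbolic component. The $n$-th preimage of their closures consists of $d^n(m-2)+2$ disks. There are infinitely many Fatou components, so $m\ge3$. Theorem B applies. ∎

## 7. Proof of Theorem A

If $\Gamma$ is not polyhedral, then $\mathcal H_\Gamma(S,\kappa)\supset\mathcal H_\Gamma(\kappa)$ is unbounded for large $\kappa$, by [LLM2, Theorem 1.1].

Assume from now on that $\Gamma$ is polyhedral. Then $\mathscr T$ is polyhedral too. In particular, two of its closed faces that meet do so in a single vertex or a single edge.

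We use three known facts.

- **(T1)** The faces of $\mathscr T$ are Jordan domains. The map $\mathcal R_\Gamma$ sends each edge homeomorphically to itself, and each closed face homeomorphically onto the complement of its interior [LLM1, §4].
- **(T2)** Every map in $\mathcal H_\Gamma$ is conjugate to $\mathcal R_\Gamma$ on its Julia set, by an orientation-preserving homeomorphism of the sphere [LLM2, §4.1].
- **(T3)** Every sequence in $\mathcal B_q^-(\kappa)$ has a subsequence carrying embedded geodesic trees of one combinatorial type, whose ends are the $q+1$ boundary fixed points. The maps move the points of these trees a bounded distance. Each critical point is at bounded distance from a branch point. The edge lengths tend to infinity, and the angles between edges are bounded below.

Fact (T3) is [LLM2, Theorem 2.10]. The angle bound comes from the proof of Lemma 2.13 there, in which the edges at a branch point converge to distinct boundary fixed points of the rescaling limit. By hyperbolic geometry, the distance from a branch point to any half-edge not containing it tends to infinity.

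**Lemma 7.1.** For polyhedral $\Gamma$, each $U_v$ is a Jordan domain. If $v\ne w$ are not adjacent in $\mathscr T$, then $\overline{U_v}\cap\overline{U_w}=\emptyset$.

*Proof.* By (T2) it suffices to treat $\mathcal R_\Gamma$, whose Julia set is locally connected. Suppose distinct internal rays of $U_v$ and $U_w$ land at the same point $z$. We must show that $v$ and $w$ are distinct and adjacent. The iterated rays stay distinct, since there are no critical points in the Julia set.

Suppose first that the orbit of $z$ avoids $\mathscr T$. At each time the two rays lie in the same face, and consecutive faces are different. If $v=w$, the two angles always lie in the same sector between consecutive fixed rays. Expansion then makes them equal, a contradiction. So $v\ne w$. Both vertices lie on two different faces, and hence they are adjacent.

Otherwise we may assume that $z$ is the repelling fixed point on an edge $e$. By local injectivity, a ray landing at $z$ that is not a half of $e$ never maps to a fixed ray. Its iterates therefore alternate between the two faces along $e$. Its vertex is then an endpoint of $e$, and its angle stays forever in the two sectors adjacent to $e$. This is impossible, because the distance to the fixed angle is multiplied by the local degree at each step. So the two rays are the two halves of $e$. ∎

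Let $f=f_k$ be a sequence in $\mathcal H_\Gamma(S,\kappa)$. By Theorem D, it suffices to find, along a subsequence, frames with fixed $m,r$ that satisfy (L) and (O).

**Step 1: the frame.** Pass to a subsequence, and place the tree from (T3) in $U_v$ for each $v\in S$. For $v\notin S$, take the star of geodesic rays in $U_v$ from the attracting fixed point to the boundary fixed points. Let $G$ be the union of all these trees, and let $P$ be its set of branch points.

The graph $G$ is obtained from $\mathscr T$ by replacing vertices with trees. By [LLM2, Lemmas 4.6 and 4.10], its dual $\Gamma'$ is simple and contains $\Gamma$ as a spanning subgraph. So $\Gamma'$ is polyhedral. The vertices $v\notin S$ remain pairwise non-adjacent in $G$.

Declare the components $U_v$ with $v\notin S$ to be free. Declare the points of $P$ in the other components to be tame. Choose $r$, independent of $k$, so that (F2) holds and $\operatorname{int}K_0$ contains all critical points and critical values.

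For large $k$, condition (F1) follows from (T3) and Lemma 7.1. Condition (F3) holds because $f^N$ maps each disk of $K_0$ into the corresponding disk of $K_N$.

**Step 2: a topological model.** Let $\psi$ be a homeomorphism taking $K_1$ to $K_0$ that is radial in the tame disks of $K_2$ and is the identity elsewhere. Put $g=\psi\circ f$ on $\overline{X_1}$.

Extend $g$ over each disk of $X_1$ by coning, sending the cone point to the point of $P$ in the image disk. If a disk contains a point of $P$, use that point as its cone point. Then $g$ is an orientation-reversing branched cover of degree $d$. It fixes $P$ pointwise and has no critical point outside $P$.

The inclusions $X_0\subset\widehat{\mathbb C}\setminus P$ and $X_1\subset\widehat{\mathbb C}\setminus g^{-1}(P)$ are homotopy equivalences. So (L) and (O) are statements about lifting homotopy classes of arcs and curves under $g$, relative to $P$. They depend only on the Thurston equivalence class of $(g,P)$ and on which points of $P$ are free.

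**Step 3: $g$ fixes $G$ up to isotopy.** Perturb $G$ slightly so that it avoids the finite set $g^{-1}(P)\setminus P$. Let $E$ be an edge with endpoints $x,x'$. Cut it into halves $E_x,E_{x'}$ at a point $z$. Take $z$ to be the Julia fixed point on $E$ if there is one, and the hyperbolic midpoint otherwise.

Both $E_x$ and $g(E_x)$ lie in a closed disk $Z_x$ that contains no point of $P$ other than $x$. If $x$ is free, take the closure of its Fatou component. If $x$ is tame, take the closure of a hyperbolic neighborhood of $E_x$ of large fixed radius. This works for large $k$ by (T3), since $g$ and $f$ differ by a bounded distance on that component.

Moreover, either $g(z)=z$, or $z$ and $g(z)$ are joined by a geodesic in $(Z_x\cap Z_{x'})\setminus P$. Hence $g\circ E$ is homotopic to $E$ relative to $P$.

By homotopy lifting, each edge $E$ has a $g$-lift homotopic to $E$. These lifts have disjoint interiors. They form a graph isotopic to $G$ relative to $P$, by the standard isotopy theorem for arc systems [FM, §§1.2 and 2.3]. After precomposing $g$ with a homeomorphism isotopic to the identity relative to $P$, we may assume $g|G=\mathrm{id}$.

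**Step 4: identification of the model.** Let $Q$ be one of the $d+1$ faces of $G$. The map $g$ reverses orientation and fixes $\partial Q$ pointwise. So a point outside $\overline Q$ has one more preimage in $Q$ than a point inside $Q$ does.

A point of any face therefore has a preimage in each of the other $d$ faces. These exhaust its $d$ preimages. It follows that $g$ maps each closed face homeomorphically onto the complement of its interior.

By (T1), $\mathcal R_{\Gamma'}$ has the same description. The Alexander trick, applied on each face, shows that $(g,P)$ is Thurston equivalent to $\mathcal R_{\Gamma'}$ marked at its critical points.

Give $\mathcal R_{\Gamma'}$ the frame whose free components correspond to the vertices $v\notin S$, and whose tame points are the remaining critical points. This is a frame by Lemma 7.1 applied to $\Gamma'$. It satisfies (L) and (O) by Lemma 6.1.

By Step 2, the frames of $f_k$ also satisfy (L) and (O) for large $k$. Theorem D gives a subsequence that converges in moduli space. ∎
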